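# Hamiltonicity has no quantum query speedup

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that deciding whether an $n$-vertex graph is Hamiltonian takes $\Theta(n^2)$ quantum queries to its adjacency matrix. The same holds for 3-colourability and for computing the independence number. The method also shows that the query exponent of $k$-clique detection is $2-\Theta(1/k)$, and that some DNF with $n^{2+\varepsilon}$ terms needs $\Omega(n)$ quantum queries.

## 1. Results and previous work

Let $Q$ denote quantum query complexity with error at most $1/3$. Graphs are given by adjacency matrices.

### Hamiltonicity

The best stated lower bound we know of is $\Omega(n^{3/2})$, proved by Berzina et al. in 2004 [1]. The best upper bound is the trivial $O(n^2)$. A Hamiltonian cycle is a certificate of size $n$, so the positive-weight adversary method cannot go beyond $n^{3/2}$ [2, 3].

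For 3-colourability, $\Omega(n^{3/2})$ follows from the bound for bipartiteness [2]. For the independence number, the clique bounds of Gilani and Zhou [4] give $\Omega(n^{2-\varepsilon})$ for every $\varepsilon>0$. Reductions from a fixed clique cannot give $\Omega(n^2)$ for any of these problems, because every fixed clique has a subquadratic algorithm.

**Theorem 1.** *Hamiltonicity (directed or undirected), 3-colourability, and computing the independence number each have quantum query complexity $\Theta(n^2)$.*

### Cliques

Detecting $K_k$ takes $O(n^{2-2/k})$ queries, and slightly fewer suffice [5]. Gilani and Zhou [4] recently proved a lower bound of $n^{2-O(1/\sqrt k)}$ and posed the problem of closing the gap between $1/\sqrt k$ and $1/k$.

**Theorem 2.** *There is an absolute constant $C$ such that, for every fixed $k\ge3$, detecting $K_k$ requires $\Omega(n^{2-C/k})$ quantum queries.*

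Our constant is large. We do not improve the bounds for small $k$, such as $\Omega(n^{13/12})$ for triangles [6].

### DNFs

Bun, Kothari and Thaler [7, Open Problem 1], following Lee, asked whether some polynomial-size DNF needs $\tilde\Omega(n)$ quantum queries. Sherstov [8] obtained $\Omega(n^{1-\delta})$ for each $\delta>0$, with a polynomial size bound that depends on $\delta$.

For depth-$d$ AND/OR circuits with $O(n)$ gates, the known bounds are $\tilde O(n^{1-2^{-d}})$ [7] and $n^{1-2^{-\Omega(d)}}$ [9]. For $d=2$ they are $O(n^{3/4})$ and $\tilde\Omega(n^{5/9})$ [9].

**Theorem 3.** *Fix $\varepsilon>0$.*

*(a) There are DNFs on $n$ variables, with width $O(\log n)$ and at most $n^{2+\varepsilon}$ terms, that require $\Omega(n)$ quantum queries.*

*(b) For each fixed $d\ge2$, there are depth-$d$ circuits with $O(n)$ gates that require $\Omega(n^{1-2^{-d}-\varepsilon})$ quantum queries.*

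The exponent 2 in (a) is optimal, since a DNF with $G$ terms has $Q=O(n^{1/2}G^{1/4})$ [9]. Part (b) determines the exponent at every depth. We do not remove the $\varepsilon$, which [7] conjectures is possible for $d=2$.

### The idea and its sources

Our construction resembles Beame and Machmouchi's lower bound for surjectivity [10]. Surjectivity is an AND of ORs of $\Theta(n^2)$ short tests "$f(i)=j$" on only $O(n)$ input symbols. It still needs $\Omega(n)$ queries, just as if the tests were independent bits. The reason is a count: there are many ways to change the answer, and any one position is involved in very few of them. So a hard search problem can be folded into a much smaller input without losing its hardness.

We fold a search over polynomially many tests into an adjacency matrix. For an existential property, the tests must sit under a single OR. The certificate barrier then rules out the relation on inputs used in [10], so we cannot invoke that theorem directly. We do a similar count on Fourier supports instead; it is condition (ii) of Lemma 5.

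Orthogonal arrays as tests, and weights on Fourier supports, come from Belovs and Špalek [11] and Belovs and Rosmanis [12]. Splitting the state at a threshold for a planted certificate appears in [13, 4]. Sherstov [8] also uses pseudorandomness to build hard DNFs. The new ingredients are logarithmic-length tests over a constant alphabet, placed on a polynomial-size family of induced matchings, and the smoothed threshold of Section 5.

## 2. A lower bound for overlapping tests

Throughout, $q$ is a power of two and $\chi$ is a nontrivial additive character of $\mathbb F_q$.

**Lemma 4 (Gilbert–Varshamov).** *If $w>3h$ and $q^h\ge2^w$, there is a linear code $\mathcal C\subseteq\mathbb F_q^w$ of dimension $3h$ whose dual has no nonzero word of weight at most $2h$.*

*Proof.* Take a uniform $(w-3h)\times w$ matrix $H$. For $u\neq0$, the word $uH$ has weight at most $2h$ with probability at most $\binom w{2h}q^{2h-w}$. The union bound over $u$ gives at most $\binom w{2h}q^{-h}<1$. For a successful $H$, let $\mathcal C=\ker H$. ∎

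Fix such a code. A *support* is a $w$-tuple of distinct coordinates in $[N]$. Given a list $\mathcal T$ of $M$ supports, with repetitions allowed, define
$$F(y)=\bigvee_{T\in\mathcal T}[\,y_T\in\mathcal C\,],\qquad y\in\mathbb F_q^N .$$
A query may read a whole symbol of $y$. Call $T$ *heavy for* $S\subseteq[N]$ if at least $h$ of its entries lie in $S$. Expectations over $T$ are uniform on $\mathcal T$.

**Lemma 5.** *Suppose $Mq^{3h-w}\le1/100$. Suppose numbers $\beta_T(S)\in[0,1]$, defined for $|S|\le s$, satisfy:*

*(i) $\beta_T(\emptyset)=0$, and $\beta_T(S)=1$ whenever $T$ is heavy for $S$;*

*(ii) $\mathbb E_T\big(\beta_T(S\cup\{j\})-\beta_T(S)\big)^2\le\eta^2$ whenever $|S\cup\{j\}|\le s$.*

*Then $Q(F)\ge\min\{s,\,1/(10\eta)\}$.*

*In particular, such numbers exist if, for every $|S|\le s$, at most an $\eta^2$ fraction of the supports are heavy for $S$.*

*Proof.* For the last sentence, let $\beta_T(S)$ be the indicator that $T$ is heavy for $S$.

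Consider an algorithm for $F$ with $t\le s$ queries. Write the oracle as
$$O_y=\sum_{j\in[N],\,a\in\mathbb F_q}\chi(ay_j)P_{j,a},$$
where $P_{j,a}$ projects onto the value $(j,a)$ of the query registers. At any time the state has an expansion
$$\psi(y)=\sum_{\sigma\in\mathbb F_q^N}\chi(\sigma\cdot y)\,v_\sigma,\qquad \sum_\sigma\|v_\sigma\|^2=1 .$$
Here $v_\sigma=0$ if the weight of $\sigma$ exceeds the number of queries made so far. Write $\beta_T(\sigma)$ for $\beta_T(\operatorname{supp}\sigma)$, and define
$$\Lambda_T\psi=\sum_\sigma(1-\beta_T(\sigma))\,\chi(\sigma\cdot y)\,v_\sigma .$$

Let $\mu$ be uniform on $\mathbb F_q^N$, and let $\mu_T$ be $\mu$ conditioned on $y_T\in\mathcal C$. For a vector-valued function $\phi(T,y)$, put
$$\|\phi\|_{\rm un}^2=\mathbb E_T\mathbb E_{y\sim\mu}\|\phi\|^2,\qquad \|\phi\|_{\rm pl}^2=\mathbb E_T\mathbb E_{y\sim\mu_T}\|\phi\|^2 .$$

*Light characters.* Call $\sigma$ *$T$-light* if it has at most $h$ nonzero entries on $T$. The characters of $T$-light vectors are orthonormal under $\mu_T$, as well as under $\mu$. To see this, take the difference of two distinct light vectors. Either it is nonzero outside $T$, or its restriction to $T$ is nonzero of weight at most $2h$ and so lies outside $\mathcal C^\perp$. In both cases its character has mean zero under $\mu_T$.

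*One query.* If $\psi$ is the state just before a query, then
$$(O\Lambda_T-\Lambda_TO)\psi=\sum_{\sigma,j,a}\big(\beta_T(\sigma+ae_j)-\beta_T(\sigma)\big)\,\chi\big((\sigma+ae_j)\cdot y\big)\,P_{j,a}v_\sigma .$$
If a coefficient is nonzero, then by (i) one of $\sigma$ and $\sigma+ae_j$ has fewer than $h$ nonzero entries on $T$. Hence $\sigma+ae_j$ is $T$-light.

The nonzero summands are therefore orthogonal under $\mu_T$: different pairs $(j,a)$ give orthogonal projectors, and for fixed $(j,a)$ different $\sigma$ give different light characters. The supports of $\sigma$ and $\sigma+ae_j$ differ at most in $j$, so (ii) gives
$$\|(O\Lambda_T-\Lambda_TO)\psi\|_{\rm pl}^2\le\eta^2\sum_{\sigma,j,a}\|P_{j,a}v_\sigma\|^2=\eta^2 .$$

*The whole algorithm.* Initially $\psi=\Lambda_T\psi$. Input-independent unitaries commute with $\Lambda_T$. For a query,
$$O\psi-\Lambda_TO\psi=O(\psi-\Lambda_T\psi)+(O\Lambda_T-\Lambda_TO)\psi,$$
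and $O_y$ is unitary for each $y$. So the final state satisfies $\|\psi-\Lambda_T\psi\|_{\rm pl}\le t\eta$.

By (i), (ii) and the triangle inequality, $\mathbb E_T\beta_T(S)^2\le(|S|\eta)^2$. Parseval's identity then gives $\|\psi-\Lambda_T\psi\|_{\rm un}\le t\eta$ as well.

Let $\Pi$ be the accepting projector. Only $T$-light characters occur in $\Pi\Lambda_T\psi$, so its two norms are equal. Thus
$$\|\Pi\psi\|_{\rm pl}-\|\Pi\psi\|_{\rm un}\le2t\eta .$$
Under $\mu_T$ we always have $F=1$. Under $\mu$ we have $F=1$ with probability at most $Mq^{3h-w}\le1/100$. The left side is therefore at least $\sqrt{2/3}-\sqrt{1/3+1/100}>1/5$. ∎

### Expander walks

For all $p$ and all $D\ge3$, there are $D$ permutations of $[p]$ whose average permutation matrix $G$ has second singular value at most $2/\sqrt D$ [14].

A *walk* on $[p]^2$ starts at a uniform point. Each step applies an independent random one of these permutations to each of the two coordinates. Counted with multiplicity, there are $p^2D^{2(\ell-1)}$ walks with $\ell$ points. We use the standard hitting bound.

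**Lemma 6.** *Let $0<\delta\le1$ and $D\ge4/\delta^2$. Let $S_1,\dots,S_\ell\subseteq[p]^2$ have density at most $\delta$. A walk $X_1,\dots,X_\ell$ has $X_i\in S_i$ for at least $r\ge1$ indices with probability at most $2^\ell(2\delta)^r$.*

*Proof.* Every positive power of $G\otimes G$ is within $\delta$, in operator norm, of the projector onto the constant vectors. Its submatrix on $S_i\times S_j$ therefore has norm at most $2\delta$. So the probability of a hit at each of $r$ specified times is at most $\delta(2\delta)^{r-1}$. Sum over the choices of times. ∎

## 3. Proof of Theorem 1

We construct a function $F$ with $Q(F)=\Omega(m^2)$ and encode it in a graph on $O(m)$ vertices.

Each test reads $\Theta(\log m)$ matrix entries. Giving each entry its own matrix would cost a logarithmic factor in the number of vertices. To avoid this, we make the entries of a test an induced matching in a fixed dense bipartite graph. The sets of rows and columns then determine the entries.

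### 3.1 Induced matchings that avoid sparse sets

Let $\ell$ be a large multiple of 16 and let $\delta=2^{-50}$. Put $A=[\ell]\times\{0,1\}^\ell$ and $K=|A|$. Define
$$\Gamma=\{((i,x),(j,z))\in A^2:\ x_j\ne z_i\}.$$
A *frame* is a sequence $(a_i,b_i)_{i\le\ell}$ in $A^2$ such that:

- $(a_i,b_j)\in\Gamma$ if and only if $i=j$;
- each element of $[\ell]$ is the first component of exactly one $a_i$ and exactly one $b_i$.

**Lemma 7.** *There is a list of $R=K^22^\ell$ frames such that, for every $S\subseteq A^2$ of density at most $\delta$, at most a $6\cdot2^{-\ell}$ fraction of them have $\ell/16$ or more pairs in $S$.*

*Proof.* Choose a uniform permutation $\pi$ of $[\ell]$ and a uniform $\ell\times\ell$ bit matrix $Z$. Set
$$a_i=(i,\ Z_{i,*}),\qquad b_i=(\pi(i),\ Z_{*,\pi(i)}\oplus e_i).$$
Membership of $(a_i,b_j)$ in $\Gamma$ compares $Z_{i,\pi(j)}$ with $Z_{i,\pi(j)}\oplus[i=j]$. So this is a frame.

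Fix $S$, and let $\delta_{ij}$ be its density among pairs with first components $i$ and $j$. Given $\pi$, the pair $(a_i,b_i)$ is uniform on half of the pairs with first components $i$ and $\pi(i)$. The event $E_i=\{(a_i,b_i)\in S\}$ thus has conditional probability at most $2\delta_{i\pi(i)}$.

We use Finner's inequality [15]: if events depend on independent variables, and each variable is read by at most two of the events, then $\Pr[\bigcap E_i]\le\prod\Pr[E_i]^{1/2}$. Given $\pi$, the bit $Z_{ij}$ is read only by $E_i$ and $E_{\pi^{-1}(j)}$, so the inequality applies.

Put $r=\ell/16$ and $\rho_i=\frac1\ell\sum_j\sqrt{2\delta_{ij}}$. Since $\ell(\ell-1)\cdots(\ell-r+1)\ge(\ell/e)^r$, every $I\subseteq[\ell]$ of size $r$ satisfies
$$\Pr\Big[\bigcap_{i\in I}E_i\Big]\le\mathbb E_\pi\prod_{i\in I}\sqrt{2\delta_{i\pi(i)}}\le e^r\prod_{i\in I}\rho_i .$$
By concavity, $\sum_i\rho_i\le\ell\sqrt{2\delta}$. Summing over $I$, the probability that at least $r$ of the events occur is at most
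$$\frac{e^r(\ell\sqrt{2\delta})^r}{r!}\le\big(16e^2\sqrt{2\delta}\big)^{\ell/16}\le2^{-\ell}.$$

Now sample $R$ frames independently. For a fixed $S$, the probability that at least $6K^2$ of them have $r$ or more pairs in $S$ is at most
$$\binom R{6K^2}2^{-6K^2\ell}\le(e/6)^{6K^2}<2^{-6K^2}.$$
There are at most $2^{K^2}$ sets $S$, so some list works for all of them. ∎

### 3.2 The hard function

Set
$$p=2^{3\ell},\quad V=A\times[p],\quad m=|V|=\ell2^{4\ell},\quad B=136,\quad w=B\ell,\quad h=w/4 .$$
The coordinates of $y$ are $[B]\times V\times V$, which we view as $B$ blocks.

To choose a support, do the following independently in each block. Take a frame $(a_i,b_i)_{i\le\ell}$ from the list and an independent walk $(u_i,v_i)_{i\le\ell}$ with $D=4/\delta^2$. Include the $\ell$ coordinates $((a_i,u_i),(b_i,v_i))$ of that block.

The number of supports is $M=(Rp^2D^{2(\ell-1)})^B=2^{O(\ell)}$. We can therefore fix a *constant* $q\ge16$ with $q^h\ge100M$. Lemma 4 supplies a code, and $Mq^{3h-w}=Mq^{-h}\le1/100$.

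**Lemma 8.** *The resulting function has $Q(F)=\Omega(m^2)$.*

*Proof.* Let $|S|\le\delta^2m^2$, and consider one block. Call $(a,b)\in A^2$ *dense* if the fibre of $S$ above it has density greater than $\delta$ in $[p]^2$. At most a $\delta$ fraction of pairs are dense.

By Lemma 7, the frame has fewer than $\ell/16$ dense pairs, except with probability $6\cdot2^{-\ell}$. Given the frame, apply Lemma 6 to the fibres above its other pairs. The walk hits fewer than $\ell/16$ of them, except with probability $2^\ell(2\delta)^{\ell/16}\le2^{-\ell}$.

Call the block *bad* if at least $\ell/8$ of its chosen coordinates lie in $S$. Each block is bad with probability at most $7\cdot2^{-\ell}$, independently of the others. A heavy support has at least $B/8=17$ bad blocks. For large $\ell$, the fraction of heavy supports is thus at most
$$2^B(7\cdot2^{-\ell})^{17}\le m^{-4}.$$
Apply Lemma 5 with $s=\delta^2m^2$ and $\eta=m^{-2}$. ∎

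### 3.3 A linear-size formula for the witnesses

A *row* is a triple $(b,u,c)\in[B]\times V\times\mathbb F_q$. A *column* is a pair $(b',v)\in[B]\times V$. They are *linked* if $b=b'$ and the $A$-components of $u$ and $v$ form a pair in $\Gamma$. A linked pair is *correct* if $y_{b,u,v}=c$.

A *witness* is a support together with a codeword. If the $i$-th coordinate of the support is $(b,u,v)$ and the $i$-th symbol of the codeword is $c$, the witness *selects* the row $\rho_i=(b,u,c)$ and the column $\kappa_i=(b,v)$.

By the definition of a frame, a witness selects $w$ distinct rows and $w$ distinct columns, and $\rho_i$ is linked to $\kappa_j$ exactly when $i=j$. Therefore
$$F(y)=1\iff\text{for some witness, all linked pairs of selected rows and columns are correct.}\tag{1}$$

**Lemma 9.** *There is a 3-CNF $\Phi$ of size $O(m)$, independent of $y$, whose variables include one variable $s_\gamma$ for each row or column $\gamma$. Its satisfying assignments, restricted to these variables, are exactly the indicator vectors of the sets selected by witnesses.*

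*Proof.* A witness is described by $O(\ell)$ bits: frame indices, starting points, step labels and a codeword. A circuit of fan-in two can check that a description is valid and compute the binary names of the selected rows and columns. It uses $O(\ell)$ lookups in the tables of frames and permutations, and a linear test for the code. This takes $2^{3\ell}\operatorname{poly}(\ell)=o(m)$ gates.

Group the rows by their block and by the first component of their element of $A$. Do the same for the columns. Exactly one member of each group is selected, and the names can be routed to their groups with $\operatorname{poly}(\ell)$ gates.

A decoder turns a $d$-bit name into its indicator vector with $O(2^d)$ gates. One decoder per group therefore costs $O(Bqm)=O(m)$ gates in total.

Finally, introduce a variable for each gate, write each gate's equation as $O(1)$ clauses, and require the validity check to accept. ∎

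We now build graphs on $O(m)$ vertices. Each adjacency entry will be constant or a function of one symbol of $y$, so a graph query can be simulated with two queries to $y$.

### 3.4 Hamiltonicity

We extend the textbook reduction from 3-SAT [16]. Create a vertex for every clause of $\Phi$, every row and every column. In the following construction, treat each row or column $\gamma$ as an extra clause $(\neg s_\gamma)$.

For each variable $x$, create a path $P_x$ with arcs in both directions, of the form

> end, plain, pair, plain, pair, …, plain, end.

It has one pair of consecutive vertices for each occurrence of $x$ in a clause $\gamma$. Name these vertices $a,a'$, with $a'$ to the right of $a$ for a positive occurrence and to the left for a negative one. Add the *detour* $a\to\gamma\to a'$. Plain vertices get no further arcs.

Let the variables be $x_1,\dots,x_\nu$. Add vertices $z_0,\dots,z_\nu$, with arcs from $z_{i-1}$ to both ends of $P_{x_i}$ and from both ends to $z_i$.

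Put $t_0=z_\nu$ and $t_w=z_0$, and add new vertices $t_1,\dots,t_{w-1}$. For $1\le i\le w$, add arcs from $t_{i-1}$ to every row and from every column to $t_i$. Finally, add an arc from a row to a column exactly when they are linked and correct.

*If $F(y)=1$, the graph is Hamiltonian.* Take a witness as in (1) and a corresponding satisfying assignment. Go from $z_0$ to $z_\nu$, traversing $P_x$ rightwards if $x$ is true and leftwards otherwise. On the way, use detours to visit each clause of $\Phi$ and each unselected row and column once. Finish with $t_{i-1}\to\rho_i\to\kappa_i\to t_i$ for $i=1,\dots,w$.

*If the graph is Hamiltonian, then $F(y)=1$.* Fix a Hamiltonian cycle. A plain vertex has only two neighbours, so both are next to it on the cycle.

Consider a pair $a,a'$ attached to $\gamma$. Each of $a,a'$ has a plain neighbour on the cycle. The other cycle-neighbour of $a$ is $a'$ or $\gamma$, and that of $a'$ is $a$ or $\gamma$. So either $a,a'$ are consecutive and neither detour arc is used, or the whole detour is used.

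The cycle therefore traverses each $P_x$ from one end to the other. The directions define an assignment, and only detours of true literals are used. Clauses of $\Phi$ can be visited only by detours, so the assignment satisfies $\Phi$. By Lemma 9, it selects the rows and columns of a witness.

No selected row or column is visited by its detour. Every column not visited by its detour is followed by one of $t_1,\dots,t_w$. The $w$ selected columns use up these $w$ vertices, so all unselected columns are visited by their detours.

Each selected row $\rho_i$ must leave by an arc to a column, and that column must now be selected. The only selected column linked to $\rho_i$ is $\kappa_i$. Hence every pair $(\rho_i,\kappa_i)$ is correct, and $F(y)=1$.

For undirected graphs, use the standard replacement of each vertex $v$ by a path $v_{\rm in},v_{\rm mid},v_{\rm out}$, and of each arc $u\to v$ by the edge $u_{\rm out}v_{\rm in}$.

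### 3.5 Colouring and independent sets

**3-colourability.** The textbook reduction turns $\Phi$ into a graph on $O(m)$ vertices with a palette triangle True, False, Base and a vertex for each literal. Its proper colourings, restricted to the literal vertices, are exactly the satisfying assignments.

For each column $\kappa$, add two adjacent vertices $\kappa'$ and $\kappa''$. Join both to False, and join $\kappa'$ to $s_\kappa$. If $s_\kappa$ is true, then $\kappa''$ must be coloured True. Otherwise $\kappa''$ can be coloured Base.

For each row $\rho$, join $s_\rho$ to $\kappa''$ exactly when $\rho$ and $\kappa$ are linked but not correct. These edges forbid precisely the selection of both members of such a pair. By (1), the graph is 3-colourable if and only if $F(y)=1$.

**Independence number.** Take an edge $\{x,\neg x\}$ for each variable. For each clause, take a clique with one vertex per literal, and join that vertex to the negation of its literal. Add the edge $s_\rho s_\kappa$ for each linked pair that is not correct.

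An independent set meeting every variable edge and every clause clique exists exactly when some satisfying assignment selects no incorrect linked pair. By (1), the independence number equals the number of variables plus the number of clauses if and only if $F(y)=1$.

**All values of $n$.** Consecutive admissible values of $m$ have bounded ratio. We can pad with plain vertices for directed Hamiltonicity, by subdividing an edge $v_{\rm in}v_{\rm mid}$ for undirected Hamiltonicity, and with isolated vertices for the other two problems. Lemma 8 then gives $\Omega(n^2)$ for all large $n$. Reading the whole matrix gives the upper bound. ∎

## 4. Proof of Theorem 2

Fix an integer $a\ge1$ and let $L$ be a large power of two. Implied constants may depend on $a$ and $k$. Set
$$g=34a,\quad h=4g,\quad w=16g,\quad p=L^g,\quad q=L^{17},$$
so that $p=q^{2a}$.

**The hard function.** The coordinates are $[w]\times[p]^2$. Each walk $(u_i,v_i)_{i\le w}$ with $D=4L^2$ gives the support $((i,u_i,v_i))_{i\le w}$. Then $M\le16^wL^{66g}$, while $q^{w-3h}=L^{68g}$. So for large $L$, Lemma 4 applies and $Mq^{3h-w}\le1/100$.

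If $|S|\le p^2/L$, then $S$ has density at most $1/L$ in each layer $\{i\}\times[p]^2$. By Lemma 6, the fraction of heavy supports is at most $2^w(2/L)^h=O(p^{-4})$. Lemma 5 gives
$$Q(F)=\Omega(p^2/L)=\Omega(L^{2g-1}).$$

**Constraints on pairs of variables.** Use variables $U_i=(u_i,c_i)\in[p]\times\mathbb F_q$ and $v_i\in[p]$ for $i\le w$. Require that consecutive $u_i$ are related by one of the $D$ permutations, and likewise for consecutive $v_i$. Require also that $y_{i,u_i,v_i}=c_i$.

It remains to enforce $c\in\mathcal C$. Split $c$ into 544 chunks of $a$ symbols. Split the $h\times w$ parity-check matrix into $a\times a$ blocks $H_{ij}$, with $i\le136$ and $j\le544$. For each block, introduce a variable $(x_{ij},z_{ij})\in(\mathbb F_q^a)^2$, which has $p$ possible values. Require that $x_{ij}$ agrees with the $j$-th chunk of $c$, symbol by symbol, and that
$$z_{i1}=0,\qquad z_{i,j+1}=z_{ij}+H_{ij}x_{ij}\ \ (j<544),\qquad z_{i,544}+H_{i,544}x_{i,544}=0 .$$

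The whole system is satisfiable if and only if $F(y)=1$. Each constraint involves at most two variables. There are $2w+136\cdot544=1088a+73984$ variables, each with at most $pq$ values.

**The graph.** Given a large $k$, take $a=\lfloor(k-73984)/1088\rfloor$. Add single-valued dummy variables until there are $k$ variables.

Make a vertex for each variable and each value that satisfies its unary constraints. Join two vertices when they belong to different variables and violate no constraint together. The $k$-cliques are exactly the solutions of the system. Each adjacency entry depends on at most one symbol of $y$.

There are at most $kL^{g+17}$ vertices. Choose the largest power of two $L$ for which this is at most $n$, and pad with isolated vertices. Detecting $K_k$ then requires
$$\Omega\big(n^{(2g-1)/(g+17)}\big)=\Omega\big(n^{2-35/(g+17)}\big)$$
queries. Since $g=k/32-O(1)$, the theorem follows for large $k$. Enlarging $C$ covers the remaining $k$. ∎

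## 5. Proof of Theorem 3

Here we can afford only about $N^2$ tests. As in the count for surjectivity, one position must then affect very few of them. The sharp threshold used so far does not ensure this, because adding one position can make many supports heavy at once. We therefore smooth it.

### 5.1 The tests

Fix an integer $a\ge4/\varepsilon$ and put $b=2a+5$. For large $h$, set
$$w=bh,\quad q=2^b,\quad W=2^w=q^h,\quad N=W^a,\quad M=N^2W .$$
Lemma 4 applies, and $Mq^{3h-w}=1/W\le1/100$.

Encode each symbol by $b$ bits. Then $F$ is a DNF on $bN$ bits, of width $bw=O(\log N)$, with $Mq^{3h}=N^{2+4/a}$ terms.

Choose the $M$ supports independently and uniformly. Let $\delta=2^{-b(3a+2)-1}$. A support is heavy for a given set of size $z\le\delta N$ with probability at most $2^w\delta^h$. So the probability that some set of size $z$ has at least $z$ heavy supports is at most
$$(NM2^w\delta^h)^z=2^{-hz}.$$
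The sum over $z\ge1$ is less than 1. We can therefore fix a list in which every set $Z$ with $|Z|\le\delta N$ has at most $|Z|$ heavy supports.

Define
$$E(Z)=\sum_{T\in\mathcal T}\binom{|T\cap Z|}{h}.$$
Then $E(Z)\le W|Z|$ whenever $|Z|\le\delta N$. Also $E$ is supermodular, since it is a sum of functions of the form $Z\mapsto[I\subseteq Z]$.

### 5.2 Smoothing the threshold

Put $s=\delta N/4$. For $|S|\le s$ and $\theta\in[0,1]$, maximize
$$f_\theta(Z)=\theta E(Z)-2W|Z|\qquad\text{over } Z\supseteq S,\ |Z|\le\delta N .$$
Call the maximum $V_S(\theta)$. Any maximizer $Z$ satisfies
$$-W|Z|\ge f_\theta(Z)\ge f_\theta(S)\ge-2W|S|,$$
so $|Z|\le2|S|\le\delta N/2$.

Let $S\subseteq S'$ have size at most $s$, with respective maximizers $Z$ and $Z'$. Then $Z\cap Z'$ is feasible for $S$, and $Z\cup Z'$ is feasible for $S'$. By supermodularity,
$$f_\theta(Z\cup Z')\ge f_\theta(Z')+f_\theta(Z)-f_\theta(Z\cap Z')\ge f_\theta(Z').$$
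So $Z\cup Z'$ is a maximizer for $S'$. It follows that each $S$ has a unique largest maximizer $Z_\theta(S)$, and that $Z_\theta(S)\subseteq Z_\theta(S')$.

The function $V_S$ is a maximum of finitely many affine functions of $\theta$. Away from finitely many points, $Z_\theta(S)$ is locally constant and $V_S'(\theta)=E(Z_\theta(S))$. Since $V_S(0)=-2W|S|$,
$$\int_0^1E(Z_\theta(S))\,d\theta=V_S(1)+2W|S| .$$
Let $S'=S\cup\{j\}$ have size at most $s$. Its feasible region is contained in that of $S$, so $V_{S'}(1)\le V_S(1)$. Hence
$$\int_0^1\big(E(Z_\theta(S'))-E(Z_\theta(S))\big)\,d\theta\le2W .\tag{2}$$

Let $\beta_T(S)$ be the measure of the set of $\theta$ for which $T$ is heavy for $Z_\theta(S)$. Condition (i) of Lemma 5 holds because $Z_\theta(\emptyset)=\emptyset$ and $S\subseteq Z_\theta(S)$.

Every support contributes a nonnegative amount to the integrand of (2). It contributes at least 1 if it is heavy for $Z_\theta(S')$ but not for $Z_\theta(S)$. Therefore
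$$\sum_T\big(\beta_T(S')-\beta_T(S)\big)^2\le\sum_T\big(\beta_T(S')-\beta_T(S)\big)\le2W .$$
This is condition (ii) with $\eta^2=2W/M=2/N^2$. Lemma 5 gives $Q(F)=\Omega(N)$.

A bit query can be simulated with two symbol queries. Consecutive values of $N$ have constant ratio, so padding with unused variables proves (a).

### 5.3 Higher depth

We follow the composition argument of [9]. It uses the theorem that $Q(f\circ g)=\Theta(Q(f)Q(g))$ for Boolean functions composed on disjoint inputs [17, 18]. Assume $\varepsilon<1$.

Replacing negated literals by new variables makes the DNFs of (a) monotone. This doubles the number of inputs and does not decrease $Q$. Their duals are monotone CNFs of the same complexity.

Put $\nu=n^{1-\varepsilon}$ and $n_i=\lfloor\nu^{2^{-i}}\rfloor$. For $1\le i<d$, let $f_i$ be such a formula on $n_i$ inputs, alternately a DNF and a CNF. In $f_1\circ\dots\circ f_{d-1}$, adjacent layers of the same type merge, leaving depth $d$. The number of gates is
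$$O\Big(\sum_{i<d}n_i^{2+\varepsilon}\prod_{j<i}n_j\Big)=O(\nu^{1+\varepsilon/2})=O(n).$$
The composition has $J=\prod_{i<d}n_i=\Theta(\nu^{1-2^{1-d}})$ inputs and query complexity $\Omega(J)$.

Replace each input by a gate of the same type as the bottom layer, on $\lfloor n/J\rfloor$ fresh variables. These gates merge into the bottom layer, so the depth and gate count are unchanged. The query complexity becomes
$$\Omega\big(J\sqrt{n/J}\big)=\Omega\big(n^{1-2^{-d}-\varepsilon}\big).$$
This proves (b). ∎

## References

1. A. Berzina, A. Dubrovsky, R. Freivalds, L. Lace, O. Scegulnaja. Quantum query complexity for some graph problems. SOFSEM 2004.
2. S. Zhang. On the power of Ambainis lower bounds. *Theoretical Computer Science*, 2005.
3. R. Špalek, M. Szegedy. All quantum adversary methods are equivalent. *Theory of Computing*, 2006.
4. A. S. Gilani, X. Zhou. Superlinear quantum query lower bounds for subgraph detection. arXiv:2609.40263.
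5. T. Lee, F. Magniez, M. Santha. A learning graph based quantum query algorithm for finding constant-size subgraphs. *Chicago Journal of Theoretical Computer Science*, 2012.
6. A. Cornelissen, A. S. Gilani, X. Zhou. A quantum lower bound for triangle finding. arXiv:2611.06751.
7. M. Bun, R. Kothari, J. Thaler. Quantum algorithms and approximating polynomials for composed functions with shared inputs. *Quantum*, 2021. arXiv:1809.02254.
8. A. Sherstov. The approximate degree of DNF and CNF formulas. STOC 2022.
9. A. Childs, S. Kimmel, R. Kothari. The quantum query complexity of read-many formulas. ESA 2012. arXiv:1112.0548.
10. P. Beame, W. Machmouchi. The quantum query complexity of AC⁰. *Quantum Information and Computation*, 2012.
11. A. Belovs, R. Špalek. Adversary lower bound for the k-sum problem. ITCS 2013.
12. A. Belovs, A. Rosmanis. On the power of non-adaptive learning graphs. *Computational Complexity*, 2014.
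13. A. Belovs. Tight quantum lower bound for k-distinctness. FOCS 2026.
14. A. Marcus, D. Spielman, N. Srivastava. Interlacing families IV: Bipartite Ramanujan graphs of all sizes. *SIAM Journal on Computing*, 2018.
15. H. Finner. A generalization of Hölder's inequality and some probability inequalities. *Annals of Probability*, 1992.
16. M. Sipser. *Introduction to the Theory of Computation*, Chapter 7.
17. P. Høyer, T. Lee, R. Špalek. Negative weights make adversaries stronger. STOC 2007.
18. B. Reichardt. Reflections for quantum query algorithms. SODA 2011.
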